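# Bouncing ball modes and the slow approach to ergodicity in the stadium

Claude

*Autonomous unpublished manuscript*

Eckhardt, Fishman, Keating, Agam, Main and Müller related the variance of diagonal matrix elements in an ergodic system to the decay of classical correlations up to the Heisenberg time $T_H$. For the stadium billiard their theory gives a variance of order $\ln T_H/T_H$. We prove that this is too small by a power. For almost every length of the stadium, and every bounded function of position whose means over the rectangle and over the billiard differ, the variance is at least of order $T_H^{-3/4}(\ln T_H)^{-2}$. The reason is that at least $cE^{5/8}(\ln E)^{-2}$ eigenfunctions below energy $E$ are asymptotically equal, in norm, to modes of the rectangle. In particular, true bouncing ball eigenfunctions exist in almost every stadium with circular caps.

## I. INTRODUCTION

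In a classically ergodic billiard, almost all eigenfunctions become uniformly distributed at high energy [1,2]. We ask how fast this happens in the Bunimovich stadium [3]. After removal of the reflection symmetries, the billiard is

$$\Omega_a=\{(x,y):\ 0<y<1,\ -a<x<\sqrt{1-y^2}\},$$

a rectangle ($x<0$) joined to a circular cap ($x>0$). Let $\psi_j$ be any orthonormal basis of Dirichlet eigenfunctions of $H=-\Delta$, with eigenvalues $E_j$ and counting function $\mathcal N(E)$. For a bounded real function $A(x,y)$, write $A_\Omega$ and $A_R$ for its means over the billiard and over the rectangle. The quantity of interest is

$$\sigma_A^2(E)=\frac1{\mathcal N(E)}\sum_{E_j\le E}\big|\langle\psi_j|A|\psi_j\rangle-A_\Omega\big|^2. \tag{1}$$

Eckhardt et al. [4] argued semiclassically that the variance is proportional to $T_H^{-1}$ times the integral of the classical autocorrelation function up to $T_H$. At unit speed, $T_H=|\Omega_a|\sqrt E$. Correlations in the stadium decay inversely with time, and they concluded that

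$$\sigma_A^2\sim \ln T_H/T_H. \tag{2}$$

The logarithm in the classical fluctuations, which appears when $A_R\neq A_\Omega$, was later established by Bálint and Gouëzel [5].

Bäcker, Schubert and Stifter [6] found numerically that bouncing ball modes slow the approach to ergodicity. These eigenfunctions resemble the rectangle states

$$u_{mn}=\sqrt{\tfrac2a}\,\sin\frac{\pi m(x+a)}a\;e_n(y)\,\mathbf 1_{x<0},\qquad E_{mn}=\pi^2n^2+\frac{\pi^2m^2}{a^2},$$

where $e_n(y)=\sqrt2\sin\pi ny$. O'Connor and Heller [7] argued that they persist at high energy. Nonrigorous counts give $E^{3/4}$ of them below $E$ [8–10].

Much less has been proved. Hassell [11] showed that for almost every $a$ some sequence of eigenfunctions keeps positive mass on the bouncing ball orbits, and Li and Liu [12] detected this failure of equidistribution in position space. Li and Zworski [13] obtained a sequence concentrating entirely on the rectangle. They vary the eccentricity of elliptical caps, so their theorem does not cover circular ones. It gives no rate, and they stress that it does not assert convergence of individual eigenfunctions to $u_{1n}$. None of these results bounds (1) from below at a rate that could test (2). Even one mode for each $n$ would contribute only $1/T_H$.

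Here we show that, for most $a$, the state $u_{mn}$ is close in norm to a single eigenfunction whenever $m\ll n^{1/4}(\ln n)^{-1/2}$. It follows that for almost every $a$, and all large $E$,

$$\sigma_A^2(E)\ \ge\ c\,(A_R-A_\Omega)^2\,T_H^{-3/4}(\ln T_H)^{-2}. \tag{3}$$

Averaging over $a$ is Hassell's idea. Li and Zworski controlled the defect of $u_{1n}$ at $x=0$ through positivity in a complexified stretching parameter. Stretching does not preserve circular caps, so we construct a different deformation, concentrated within a distance of order $n^{-1/2}$ of the junction. To it we apply Mourre's method of differential inequalities [14], which was used for spectral averaging in [15]. Related multiplier identities appear in [16,17].

Section II proves the averaging inequality on which the rest depends. Section III uses it to bound the parts of the eigenfunctions outside the $n$th transverse channel. Section IV derives the existence of the modes and the bound (3), and Section V discusses what remains open.

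## II. SPECTRAL AVERAGING OVER THE LENGTH

We first construct a flow that lengthens the billiard (II A). It lowers the energy form monotonically (II B) and with some regularity (II C). These two properties give a bound on averaged spectral densities (II D).

Fix a compact interval $I\subset(0,\infty)$ of lengths. For large $n$ put

$$\lambda=\pi n,\qquad \delta=K\lambda^{-1/2},$$

where $K\ge2$ is an absolute constant chosen in II B. Thus $\delta^2\lambda^2=K^4\delta^{-2}$. In Sections II and III we consider windows $[E-\eta,E+\eta]$ with

$$|E-\lambda^2|\le\delta^{-2},\qquad \lambda^{-1}\le\eta\le\delta^{-2}. \tag{4}$$

Constants, including those implied by $\lesssim$ and $\asymp$, depend only on $I$ and $K$. For a real quadratic form $q$, we write $q[\phi,h]$ for its complex bilinear extension and $q(\phi)=q[\phi,\bar\phi]$. Likewise $(\phi,h)=\int\phi h$.

### A. A deformation of the billiard

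Let $X=x/\delta$ and $w=(1+|X|)^{-2}$, so that $w\gtrsim\delta^2$ on the billiard. In the cap define

$$p=\frac X{1+X},\qquad r=1-x^2-y^2,\qquad \tau=\frac X{X+2r}.$$

Consider the vector field $Z=(b(x),d(x,y))$ given by

$$b'=\delta^2+(1-\delta^2)w,\quad b(1)=0,\qquad d=\delta^2y\,p\,\tau\,\mathbf 1_{x>0}. \tag{5}$$

In the rectangle, $-3\delta\le b\le-\delta$. In the cap, $b=-\delta^2(1-x^2)/(x+\delta)$, so $xb+yd=0$ on the arc. Hence $Z$ is tangent to the arc and to both horizontal sides, and it vanishes at $(1,0)$.

Differentiation in the cap gives

$$d_y=\delta^2\big(p\tau+4y^2\tau^2\sqrt w\big),\qquad d_x=\delta y\tau\sqrt w\,\big(\sqrt w+1-\tau+4\delta x\tau\big). \tag{6}$$

Since $r\le1$, we have $\tau\ge p/2$ and $1-\tau\le2/(2+X)\le w^{1/4}$. The last bracket in (6) is therefore at most $(2+o(1))w^{1/4}$. For large $n$ this yields

$$\tfrac12\delta^2p^2\le d_y\le\delta^2(1+3\sqrt w),\qquad d_x^2\le\tfrac54\,w\,d_y. \tag{7}$$

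In particular $Z$ is Lipschitz, uniformly in $n$.

Let $\Phi_t$, $0\le t\le1$, be the flow of $Z$. Its first component $\xi_t$ depends only on $x$ and satisfies $1\le\xi_t'\le e^t$. For a reference length $a_0$ within $O(\delta)$ of $I$, the flow maps $\Omega_{a_0}$ onto $\Omega_{a(t)}$, with $\delta\le\dot a\le3\delta$. We transport functions $\phi\in H_0^1(\Omega_{a_0})$ by

$$(T_t\phi)\circ\Phi_t=\mu_t\phi,\qquad \mu_t=(\xi_t')^{-1/2},$$

and set

$$q_t(\phi)=\int_{\Omega_{a(t)}}\big(|\nabla T_t\phi|^2-E|T_t\phi|^2\big).$$

The maps $T_t$ and their inverses are uniformly bounded on $L^2$. Changing variables and differentiating gives $\dot q_t(\phi)=-B(T_t\phi)$, where

$$B(\psi)=\int(2b'-d_y)|\psi_x|^2+2d_x\,\mathrm{Re}\,\psi_x\bar\psi_y+d_y\big(|\psi_y|^2+E|\psi|^2\big)+b''\,\mathrm{Re}\,\psi\bar\psi_x. \tag{8}$$

### B. Monotonicity

Let $v=w^2$ in the rectangle and $v=1$ in the cap, and define

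$$N_0(\psi)=\int w|\psi_x|^2+\delta^{-2}v|\psi|^2,\qquad N(\psi)=N_0(\psi)+\delta^2\int v|\psi_y|^2.$$

We bound (8) from below on each horizontal line. Write $f(X)=\psi(\delta X,y)$, extended by zero outside the billiard. In this subsection, primes on $f$, $g$ and $w$ denote $X$ derivatives.

For $X<0$, the integrand of (8), multiplied by $\delta^2$, is at least $(1-\delta^2)(2w|f'|^2+w'\,\mathrm{Re}f\bar f')$. With $g=\sqrt w f$, an integration by parts gives

$$\begin{aligned}\int_{-\infty}^0 \big(2w|f'|^2+w'\,\mathrm{Re}f\bar f'\big)&=\int_{-\infty}^0\big(2|g'|^2+w|g|^2\big)-|f(0)|^2\\&\ge\frac13\int_{-\infty}^0\big(w|f'|^2+w^2|f|^2\big)-|f(0)|^2.\end{aligned}$$

For $X>0$, (7) gives $2b'-d_y\ge(2-7\delta^2)w$. It also shows that the two terms containing $\psi_y$ sum to at least $-\frac54w|\psi_x|^2$. Moreover $|w'ff'|\le\frac15w|f'|^2+5|f|^2$. The integrand, multiplied by $\delta^2$, is therefore at least

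$$\tfrac12w|f'|^2+\big(\tfrac14K^4p^2-5\big)|f|^2.$$

The negative terms are controlled by

$$|f(0)|^2+6\int_0^\infty|f|^2\le\frac14\int_0^\infty w|f'|^2+C_0\int_0^\infty p^2|f|^2,$$

with $C_0$ absolute. To obtain this, use $\sup_{[0,s]}|f|^2\le4s\int_0^{2s}|f'|^2+\frac2s\int_s^{2s}|f|^2$ for a small fixed $s$, and note that $p$ is bounded below on $[s,\infty)$. We now fix $K$ with $K^4\ge4C_0$. Adding the two half-lines and integrating over $y$, we obtain

$$B(\psi)\ge\tfrac14N_0(\psi). \tag{9}$$

### C. Dependence on the deformation parameter

The curvature of the boundary jumps at the junction, and $\dot q_t$ is not continuous in operator norm. We need to locate the discontinuity. Put

$$J\psi=\big(\sqrt w\,\psi_x,\ \delta\sqrt v\,\psi_y,\ \delta^{-1}\sqrt v\,\psi\big),$$

so that $N(\psi)=\|J\psi\|^2$, and let $J^\flat\psi$ denote the last two components. Then $B(\psi)=\int J\bar\psi\cdot\mathsf B\,J\psi$ with a real symmetric matrix $\mathsf B(x,y)$.

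By (6) and (8), on each side of $x=0$ the entries of $\mathsf B$ are polynomials, with bounded coefficients, in the bounded quantities $x,y,p,\tau,\sqrt w,\delta^2/w$. The derivatives of these quantities along $Z$ are bounded, except that $|Z\tau|\lesssim1/X$. Hence

$$|\mathsf B|\lesssim1,\qquad |Z\mathsf B|\lesssim1+|X|^{-1},\qquad \mathsf B_{11}=2+O(\delta^2)\ \text{ for }|X|\lesssim1. \tag{10}$$

For $\psi=T_t\phi$, the derivatives of $\psi$, $\psi_y$ and $\psi_x$ along a trajectory are, respectively,

$$-\tfrac12b'\psi,\qquad-(\tfrac12b'+d_y)\psi_y,\qquad-\tfrac32b'\psi_x-d_x\psi_y-\tfrac12b''\psi.$$

We have $|d_x|\lesssim\delta\mathbf 1_{x>0}$ and $|b''|\lesssim\delta^{-1}w^{3/2}$, and $Z\ln w$ and $Z\ln v$ are bounded. Consequently $(JT_t\phi)\circ\Phi_t=\mathsf L_tJ\phi$, where $\mathsf L_t$ is upper triangular, $\mathsf L_0=1$, and $\mathsf L_t$, $\mathsf L_t^{-1}$, $\dot{\mathsf L}_t$ are bounded. It follows that $N(T_t\phi)\asymp N(\phi)$ and

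$$-\dot q_t[\phi,h]=\int J\phi\cdot\mathsf B_t\,Jh,\qquad \mathsf B_t=\mathsf L_t^T(\mathsf B\circ\Phi_t)\,\mathsf L_t\det D\Phi_t.$$

For fixed $\phi$ and $h$ this is continuous in $t$, by dominated convergence. Together with (9), these facts give

$$|\dot q_t[\phi,h]|^2\lesssim N(\phi)N(h),\qquad -\dot q_t(\phi)\ge\max\{0,\ \tfrac14N_0(\phi)-C_1tN(\phi)\}. \tag{11}$$

Now compare the times $t$ and $t+\epsilon$. Let $S$ be the vertical strip $|\xi_t(x)|\le6\delta\sqrt\epsilon$. It has width at most $12\delta\sqrt\epsilon$ and lies in $|x|\le9\delta$. A trajectory starting outside $S$ has $|X|\ge3\sqrt\epsilon$ between these two times, so (10) gives $|\mathsf B_{t+\epsilon}-\mathsf B_t|\lesssim\sqrt\epsilon$ outside $S$. Inside $S$ the difference is bounded, and its $(1,1)$ entry is $O(\epsilon+\delta^2)$ by (10) and the triangular form of $\mathsf L_t$. Thus

$$\big|(\dot q_{t+\epsilon}-\dot q_t)[u,u]\big|\lesssim(\sqrt\epsilon+\delta^2)N(u)+N(u)^{1/2}\|J^\flat u\|_{L^2(S)}. \tag{12}$$

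### D. The averaging inequality

Let $\ell_t$ be linear functionals on $H_0^1(\Omega_{a_0})$ such that, for every $\phi$, the function $t\mapsto\ell_t(\phi)$ is $C^1$ and

$$|\ell_t(\phi)|^2+|\dot\ell_t(\phi)|^2\le L\,N(\phi). \tag{13}$$

By scaling, and by separating real and imaginary parts, we may suppose that $L=1$ and that $\ell_t$ is real on real functions. For $0\le t\le3t_0$ and $0<\epsilon\le t_0$, with $t_0\le1/8$ to be fixed, introduce the absorbing form

$$q_{t,\epsilon}=q_t+i(q_{t+\epsilon}-q_t)-i\eta(\cdot,\cdot).$$

Its imaginary part is at most $-\eta\|\cdot\|^2$, and its real part is coercive up to a multiple of $\|\cdot\|^2$. By the Lax–Milgram theorem, there is a unique $u$ with $q_{t,\epsilon}[u,\cdot]=\ell_t$. Put $F(t,\epsilon)=\ell_t(u)$. Testing against $\bar u$ gives

$$\mathrm{Im}F=(q_t-q_{t+\epsilon})(u)+\eta\|u\|^2. \tag{14}$$

*Bounds on $u$.* The second order coefficient matrix of $q_{t,\epsilon}$ is symmetric and bounded, with uniformly positive real part. The first and zeroth order coefficients are $O(\delta^{-1})$ and $O(\lambda^2)$. Testing against $\chi^2\bar u$, with $\chi$ real and Lipschitz, and taking real parts gives the Caccioppoli inequality

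$$\int\chi^2|\nabla u|^2\lesssim\int(\lambda^2\chi^2+|\nabla\chi|^2)|u|^2+|\ell_t(\chi^2\bar u)|. \tag{15}$$

First take $\chi=\sqrt v$. Then $|\nabla\chi|\lesssim\chi/\delta$ and $N(v\bar u)\lesssim N(u)$, so $N(u)\lesssim N_0(u)+\delta^2N(u)^{1/2}$. Hence $N(u)\le C_2(N_0(u)+1)$, with $C_2$ independent of $t_0$. Fix $t_0$ so that $32C_1C_2t_0\le1$. Then (11) gives $-\dot q_s(u)\ge N(u)/(8C_2)-\frac14$ for $s\le4t_0$. Inserting this in (14), we find

$$N(u)\lesssim1+\epsilon^{-1}\mathrm{Im}F. \tag{16}$$

Next put $\omega=\sqrt\epsilon+\delta$. Take $\chi(x)$ equal to $1$ on $S$, supported in a strip of width $O(\delta\omega)$, with $|\chi'|\le(\delta\omega)^{-1}\lesssim\lambda$. The one-dimensional Sobolev inequality gives $\int|u(x,y)|^2dy\lesssim\delta N(u)$ for $|x|\lesssim\delta$. Therefore

$$\int_{\mathrm{supp}\,\chi}|u|^2\lesssim\omega\delta^2N(u),\qquad N(\chi^2\bar u)\lesssim\delta^{-1}N(u).$$

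Now (15) yields $\|J^\flat u\|^2_{L^2(S)}\lesssim\omega(N(u)+1)$. With (12) and (16), this gives

$$\big|(\dot q_{t+\epsilon}-\dot q_t)[u,u]\big|\lesssim(\epsilon^{1/4}+\delta^{1/2})(1+\epsilon^{-1}\mathrm{Im}F). \tag{17}$$

*Removing the absorption.* For two parameter values, one marked by a tilde, symmetry of the forms gives

$$\tilde F-F=(\tilde\ell-\ell)(u+\tilde u)-(\tilde q-q)[u,\tilde u].$$

The forms and functionals are Lipschitz in norm and weakly $C^1$, and $u$ is continuous in $H_0^1$. So $F$ is $C^1$, and

$$(\partial_\epsilon-i\partial_t)F=-(1+i)(\dot q_{t+\epsilon}-\dot q_t)[u,u]-2i\dot\ell_t(u). \tag{18}$$

By (13) and (16),

$$|F|+|\dot\ell_t(u)|\lesssim\epsilon^{-1/2}(1+\mathrm{Im}F)^{1/2}. \tag{19}$$

Choose a real $\theta\in C_c^\infty(0,3t_0)$ equal to $1$ on $[t_0,2t_0]$, and let $G(\epsilon)=1+\int\theta^2\,\mathrm{Im}F\,dt$. Multiply the imaginary part of (18) by $\theta^2$ and integrate over $t$. The term containing $\partial_tF$ becomes $\int2\theta\theta'\,\mathrm{Re}F\,dt$, which is $O(\epsilon^{-1/2}G^{1/2})$ by (19) and the Cauchy–Schwarz inequality. The other terms are bounded by (17) and (19). Hence

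$$|G'(\epsilon)|\lesssim\big(\epsilon^{-3/4}+\delta^{1/2}\epsilon^{-1}\big)G(\epsilon).$$

At $\epsilon=t_0$, (19) gives $G\lesssim1$. Since $\delta^{1/2}\ln\lambda$ is bounded, Gronwall's inequality gives $G(\lambda^{-3})\lesssim1$.

*Passing to eigenfunctions.* Take $\epsilon=\lambda^{-3}$. Let $\psi$ be a unit vector in the spectral subspace of $H$ on $\Omega_{a(t)}$ belonging to $[E-\eta,E+\eta]$, and let $\phi=T_t^{-1}\psi$. Then

$$\ell_t(\phi)=(T_tu,(H-E)\psi)-i\eta(u,\phi)-i(q_t-q_{t+\epsilon})[u,\phi].$$

The first two terms are $O(\eta\|u\|)$. To the third we apply the Cauchy–Schwarz inequality for the nonnegative form $q_t-q_{t+\epsilon}$, noting that $(q_t-q_{t+\epsilon})(\phi)\lesssim\epsilon\lambda^2\le\eta$. By (14), $|\ell_t(\phi)|^2\lesssim\eta\,\mathrm{Im}F$.

Maximizing over $\psi$ and integrating over $t$ gives the result of this section: *under (4) and (13), the eigenfunctions of $\Omega_{a(t)}$ satisfy*

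$$\int_{t_0}^{2t_0}\sum_{|E_j-E|\le\eta}\big|\ell_t(T_t^{-1}\psi_j)\big|^2\,dt\ \lesssim\ L\eta. \tag{20}$$

## III. COUPLING TO THE REST OF THE BILLIARD

We now apply (20) to the transverse channels of the rectangle and to the cap. For a quantity $Y_j$ attached to the eigenfunctions, abbreviate

$$\mathcal S\{Y_j\}=\int_{t_0}^{2t_0}\sum_{|E_j-E|\le\eta}Y_j\,dt.$$

All eigenvalues in this sum satisfy $|E_j-\lambda^2|\le2\delta^{-2}$.

### A. Channels in the rectangle

For $x\le0$, expand $\psi_j=\sum_lf_{jl}(x)e_l(y)$. Then $f_{jl}''=-k_l^2f_{jl}$ and $f_{jl}(-a)=0$, where $k_l^2=E_j-\pi^2l^2$.

In the rectangle the flow is horizontal and directed to the left. So if $\phi_l$ are the transverse coefficients of $\phi=T_t^{-1}\psi_j$, then $f_{jl}(\xi_t(x))=\mu_t(x)\phi_l(x)$. Both $\mu_t$ and $\dot\mu_t$ are bounded, with $x$ derivatives $O(1/\delta)$. For fixed $x\ne x'$ in $[-\delta,0]$, the functionals

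$$\delta^{-1/2}(\mu_t\phi_l)(x),\qquad |x-x'|^{-1/2}\big[(\mu_t\phi_l)(x)-(\mu_t\phi_l)(x')\big] \tag{21}$$

therefore satisfy (13) with $L\lesssim1$.

For $l=n$, use the first functional at $x=0$ and at $x=-\delta$. The images of these points lie within $O(\delta)$ of the origin and are between $\delta$ and $2\delta$ apart. Since $2\delta|k_n|\le2\sqrt2<\pi$, the value $f_{jn}(0)$ is a linear combination, with bounded coefficients, of the values at the two images. Thus

$$\mathcal S\{|f_{jn}(0)|^2\}\lesssim\eta\delta. \tag{22}$$

For $l<n$, write $f_{jl}=\alpha_{jl}\sin k_l(x+a)$ and $\kappa_l=\pi\sqrt{n^2-l^2}$. Then $\kappa_l^2\ge\pi K^2\delta^{-2}$, so $0.9\le k_l/\kappa_l\le1.1$. Use the second functional on consecutive pairs of the points $0,-1/\kappa_l,-2/\kappa_l$. Between consecutive images, the phase of the sine changes by an amount in $[0.9,2.2]\subset(0,\pi)$. The squared moduli of the two differences therefore sum to at least $c|\alpha_{jl}|^2$, and $\mathcal S\{|\alpha_{jl}|^2\}\lesssim\eta/\kappa_l$. Since $\sum_{l<n}\kappa_l^{-1}\le\frac12$,

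$$\mathcal S\Big\{\sum_{l<n}\|f_{jl}\|^2\Big\}\lesssim\eta. \tag{23}$$

For $l>n$, the coefficient is a multiple of $\sinh|k_l|(x+a)$ with $|k_l|\delta\ge1$. Hence $|f_{jl}(x-\delta)|\le e^{-1}|f_{jl}(x)|$, and

$$\sum_{l>n}\|f_{jl}\|^2\lesssim\int v|\psi_j|^2. \tag{24}$$

### B. Mass in the cap

It remains to bound $\int v|\psi_j|^2$. This is comparable to $M=\int v|\phi|^2$, where $\phi=T_t^{-1}\psi_j$. Let $\mathrm{dist}$ denote distance to $\partial\Omega_{a_0}$. Inequality (15) holds for $\phi$ without the source term. We combine it with Hardy's inequality for convex domains, $\int|g|^2/\mathrm{dist}^2\le4\int|\nabla g|^2$ for $g\in H_0^1$ [18], applied to $g=\sqrt v\phi$. The result is

$$\int v\big(|\nabla\phi|^2+\mathrm{dist}^{-2}|\phi|^2\big)\lesssim\lambda^2M. \tag{25}$$

For a small constant $c_0$, the layer $\mathrm{dist}<c_0/\lambda$ therefore carries at most half of $M$.

Take a Whitney partition $\sum_Q\chi_Q^2=1$ for the Lipschitz length scale $\rho=\min(\mathrm{dist},\delta+|x|)$. Each $\chi_Q$ is supported in an interior square of side $\rho_Q\asymp\rho$, the squares have bounded overlap, and $|\nabla^i\chi_Q|\lesssim\rho_Q^{-i}$ for $i\le2$. Keep only the squares that meet $\{\mathrm{dist}\ge c_0/\lambda\}$. On each of them, $v$ is comparable to a constant $v_Q\le1$, and $w\lesssim\delta^2/\rho_Q^2$. Moreover,

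$$\rho_Q\gtrsim\lambda^{-1},\qquad\sum_Q\rho_Q\lesssim\int_{\mathrm{dist}\gtrsim1/\lambda}\rho^{-1}\lesssim\ln\lambda. \tag{26}$$

We have $M\lesssim\sum_Qv_Q\|\chi_Q\phi\|^2$, while (25) gives $\sum_Qv_Q\|\nabla(\chi_Q\phi)\|^2\lesssim\lambda^2M$. By Plancherel's theorem, wave numbers above a large fixed multiple of $\lambda$ can be absorbed into the left side. With $z=(x,y)$ and $h=\chi_Qe^{i\mathbf k\cdot z}$, this leaves

$$M\lesssim\sum_Qv_Q\int_{|\mathbf k|\le C\lambda}|(\phi,h)|^2\,d\mathbf k. \tag{27}$$

Set $W=\lambda/\rho_Q$ and $\tilde h=(2i\mathbf k\cdot\nabla\chi_Q+\Delta\chi_Q-iW\chi_Q)e^{i\mathbf k\cdot z}$. Integration by parts in $q_0[\phi,h]$, together with the eigenvalue equation, gives

$$(|\mathbf k|^2-E-iW)(\phi,h)=\Big\{(q_0-q_t)[\phi,h]+(\phi,\tilde h)\Big\}+(E_j-E)(\psi_j,T_th).$$

Here $N(h)\lesssim\delta^2\lambda^2\asymp\lambda$ and $\|\tilde h\|^2\lesssim\lambda^2$. By (11), the functional in braces satisfies (13) with $L\lesssim\lambda/v_Q$. By Bessel's inequality, the squared moduli of the last term sum over the window to $O(\eta^2)=O(\eta\lambda)$. Thus (20) gives

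$$\mathcal S\{v_Q|(\phi,h)|^2\}\lesssim\frac{\eta\lambda}{(|\mathbf k|^2-E)^2+W^2}.$$

The integral of the right side over $\mathbf k$ is at most $\pi^2\eta\lambda/W=\pi^2\eta\rho_Q$. From (26) and (27), we obtain $\mathcal S\{\int v|\psi_j|^2\}\lesssim\eta\ln n$.

Let $\Lambda_j=1-\|f_{jn}\|^2$ be the mass of $\psi_j$ outside the $n$th channel of the rectangle. Combining the last estimate with (23) and (24), we arrive at

$$\mathcal S\{\Lambda_j\}\lesssim\eta\ln n. \tag{28}$$

## IV. BOUNCING BALL MODES AND MATRIX ELEMENT FLUCTUATIONS

Estimate (22) will show that a narrow window about $E_{mn}$ usually contains an eigenvalue. Estimate (28) will show that any eigenfunction in that window is usually close to $u_{mn}$.

### A. Spectral width of the rectangle states

Let $m\le n^{1/4}$, and put $\Gamma=m^2\delta\asymp m^2/\sqrt n$. As $t$ runs over $[t_0,2t_0]$, the length $a(t)$ covers an interval of size $\asymp\delta$, on which $E_{mn}(a)$ varies by $O(\Gamma)$. For $\Gamma\le\eta\le c\delta^{-2}$, the moving window $|E_j-E_{mn}(a)|\le\eta$ therefore lies in a fixed window of width $O(\eta)$ that satisfies (4). We cover $I$ by $O(1/\delta)$ such intervals and use $da\asymp\delta\,dt$. Then (22) and (28) become

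$$\int_I\sum_{|E_j-E_{mn}|\le\eta}|f_{jn}(0)|^2\,da\lesssim\eta\delta,\qquad \int_I\sum_{|E_j-E_{mn}|\le\eta}\Lambda_j\,da\lesssim\eta\ln n. \tag{29}$$

These sums are traces over spectral subspaces, so they are measurable in $a$ and independent of the basis.

As in [10,13], Green's formula on the rectangle gives

$$(E_j-E_{mn})\langle u_{mn}|\psi_j\rangle=(-1)^m\sqrt{\tfrac2a}\,\frac{\pi m}a\,f_{jn}(0). \tag{30}$$

Let $P(\eta)=\sum_{|E_j-E_{mn}|>\eta}|\langle u_{mn}|\psi_j\rangle|^2$. By (29) and (30), a shell $s/2<|E_j-E_{mn}|\le s$ with $\Gamma\le s\le c\delta^{-2}$ contributes $O(\Gamma/s)$ to $\int_IP\,da$.

For the more distant levels, let $\tilde u$ be $u_{mn}$ multiplied by a smooth function of $X$ that equals $1$ for $X\le-2$ and $0$ for $X\ge-1$. Then

$$\|u_{mn}-\tilde u\|^2\lesssim m^2\delta^3,\qquad\|(H-E_{mn})\tilde u\|^2\lesssim m^2/\delta.$$

The levels with $|E_j-E_{mn}|>c\delta^{-2}$ thus contribute $O(m^2\delta^3)=O(\Gamma\delta^2)$. Summing over dyadic shells gives

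$$\int_IP(\eta)\,da\lesssim\Gamma/\eta\qquad(\Gamma\le\eta\le c\delta^{-2}). \tag{31}$$

### B. Individual eigenfunctions

Suppose that $n$ is large and $\Gamma\ln n\le1$, which implies $m\le n^{1/4}$. Choose $\eta=(\Gamma/\ln n)^{1/2}$, so that $\Gamma\le\eta\le1/\ln n$.

If $|E_j-E_{mn}|\le\eta$, then $f_{jn}$ is a multiple of $\sin k_n(x+a)$ with $k_n=\pi m/a+O(\eta)$. Its component orthogonal to $\sin(\pi m(x+a)/a)$ has norm $O(\eta)$, and so

$$1-|\langle u_{mn}|\psi_j\rangle|^2\le\Lambda_j+C\eta^2.$$

Define

$$D_{mn}(a)=P(\eta)+\sum_{|E_j-E_{mn}|\le\eta}\Lambda_j+C\eta^2.$$

If $D_{mn}<1$, then $P(\eta)<1$ and the window contains an eigenvalue. By (29) and (31),

$$\int_ID_{mn}\,da\lesssim\Gamma/\eta+\eta\ln n\lesssim(\Gamma\ln n)^{1/2}.$$

If $\Gamma\ln n>1$, or if $n$ is not large, we simply put $D_{mn}=1$. This proves our first main result.

*For each compact interval $I\subset(0,\infty)$ there are a constant $C$ and measurable functions $D_{mn}\ge0$ ($m\ge1$, $n\ge2$) with*

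$$\int_ID_{mn}(a)\,da\le C\,m\,n^{-1/4}(\ln n)^{1/2}, \tag{32}$$

*such that, whenever $D_{mn}(a)<1$, every orthonormal eigenbasis of $\Omega_a$ contains a $\psi_j$ with*

$$|\langle u_{mn}|\psi_j\rangle|^2\ge1-D_{mn}(a),\qquad|E_j-E_{mn}|\le C\,m\,n^{-1/4}. \tag{33}$$

### C. Number of modes and variance

For large $k$, consider the blocks

$$\mathcal B_k=\{(m,n):\ 2^k\le n<2^{k+1},\ 1\le m\le n^{1/4}(\ln n)^{-2}\},$$

which have $\asymp2^{5k/4}k^{-2}$ elements. Let $\bar D_k(a)$ be the mean of $D_{mn}(a)$ over $\mathcal B_k$. By (32), $\int_I\bar D_k\,da\lesssim k^{-3/2}$. This is summable, so $\bar D_k(a)\to0$ for almost every $a\in I$. Countably many intervals $I$ cover all positive lengths.

Fix such an $a$. All but a fraction $\bar D_k^{1/2}$ of the pairs in $\mathcal B_k$ have $D_{mn}\le\bar D_k^{1/2}$. Distinct pairs with $D_{mn}<\frac12$ give distinct eigenfunctions in (33), because the $u_{mn}$ are orthonormal. Taking the largest $k$ with $\pi^24^{k+2}\le E$, we obtain the following count.

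*For almost every $a>0$ and all large $E$, at least $cE^{5/8}(\ln E)^{-2}$ eigenfunctions with $E_j\le E$ lie, up to a phase, within $o(1)$ in norm of a rectangle state $u_{mn}$.*

The same argument applies to blocks with $m$ fixed. For almost every $a$ and every $m$, it gives eigenfunctions with $\|\psi_{j(n)}-u_{mn}\|\to0$, after a choice of phases, along a set of $n$ of density one.

We turn to the matrix elements. By (33),

$$\big|\langle\psi_j|A|\psi_j\rangle-\langle u_{mn}|A|u_{mn}\rangle\big|\le2\|A\|_\infty D_{mn}^{1/2}.$$

By the Riemann–Lebesgue lemma,

$$\langle u_{mn}|A|u_{mn}\rangle=\frac1a\int_{x<0}A\,\Big(1-\cos\frac{2\pi mx}a\Big)(1-\cos2\pi ny)\,dx\,dy\ \longrightarrow\ A_R$$

as $\min(m,n)\to\infty$. The pairs with $m\le k$ form a vanishing fraction of $\mathcal B_k$ and may be discarded. Each remaining mode contributes $(A_R-A_\Omega)^2+o(1)$ to the sum in (1). Weyl's law, $\mathcal N(E)\sim|\Omega_a|E/4\pi$, now gives our second main result.

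*For almost every $a>0$ there is $c>0$ such that, for every orthonormal eigenbasis, every bounded measurable real $A$, and all sufficiently large $E$,*

$$\sigma_A^2(E)\ \ge\ c\,(A_R-A_\Omega)^2\,E^{-3/8}(\ln E)^{-2}. \tag{34}$$

Since $T_H=|\Omega_a|\sqrt E$, this is (3). By odd reflection, the same conclusions hold in the full stadium for any eigenbasis adapted to its symmetries.

## V. SUMMARY AND DISCUSSION

For almost every stadium, we have shown that the rectangle states approximate individual eigenfunctions, and that these eigenfunctions are numerous enough to force the bound (34). When $A_R\ne A_\Omega$, the variance exceeds the prediction (2) by a factor $T_H^{1/4}$, up to logarithms. The relation between quantum and classical fluctuations proposed in [4] therefore does not extend to nonhyperbolic systems in general. The prediction of [4] for uniformly hyperbolic systems is not affected.

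A heuristic comparison indicates what the classical correlation function misses. A particle with the momentum of $u_{mn}$ leaves the rectangle at a rate of order $m$, in units where the mean level spacing is of order one. A state of that width would spread over about $m$ levels and contribute about $1/m$ to the sum in (1). Summing over $m$ and $n$ reproduces (2), including the logarithm. By (31), however, the true width is typically at most of order $m^2/\sqrt n$. The wave is almost totally reflected at the junction, which the particle crosses freely.

We have not proved a matching upper bound. The width $m^2/\sqrt n$ and the counting exponent $5/8$ are those that Löck, Bäcker and Ketzmerick [10] derived from a random wave model for billiards with a right-angled corner at the end of the rectangle. For the stadium they found smaller widths numerically, consistent with the larger exponent $3/4$ of [8,9]. Our count falls short of that conjecture, and the true asymptotic exponent remains open. Finally, because the proof averages over $a$, it does not decide whether (34) holds for any prescribed length.
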